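\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=20mm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\jw}{\langle w\rangle}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Landau equation with Coulomb potential]
{Exponential decay of spatial inhomogeneities for the Landau equation
with Coulomb potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Landau equation on the torus with Coulomb potential and
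collision frequency $\nu\in(0,1]$, for small perturbations of a Maxwellian
with tails of order $e^{-q|v|^s}$, $0<s\le2$. We prove that the solution
approaches its spatial average at the rate
$\exp(-c\min\{t,(\nu t^3)^{s/(s+3)}\})$, uniformly in $\nu$, and that the
exponent $s/(s+3)$ in this uniform bound is optimal. For $s\ge3/2$, and so
for Gaussian tails, the decay is exponential, although the collision operator
has no spectral gap. To our knowledge the best previous rate for $\nu=1$ was
$\exp(-ct^{s/3})$.

\medskip
\noindent\textbf{Keywords:} Landau equation; Coulomb potential; enhanced
dissipation; exponential decay; chain argument

\medskip
\noindent\textbf{MSC 2020:} 35Q20; 35B40; 82C40.
\end{abstract}

\section{Introduction}
The Landau equation is the basic kinetic model for collisions in a plasma.
On $\T^3=(\R/2\pi\mathbb Z)^3$, with normalized Lebesgue measure, it reads
\begin{equation}\label{e1-1}
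\partial_tF+v\cdot\nabla_xF=\nu\,Q(F,F),\qquad t>0,\ x\in\T^3,\ v\in\R^3,
\end{equation}
where $\nu\in(0,1]$ is the collision frequency. For the Coulomb potential, put
$$
a(z)=\frac1{|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big),\qquad
b(z)=\operatorname{div}a(z)=-\frac{2z}{|z|^3},\qquad
A[G]=a*_vG,\quad B[G]=b*_vG.
$$
Then
\begin{equation}\label{e1-2}
J(G,f):=A[G]\nabla_vf-B[G]f,\qquad
Q(G,f):=\nabla_v\cdot J(G,f)=A[G]:\nabla_v^2f+8\pi Gf.
\end{equation}
The Maxwellian $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$ is a stationary solution. We
write $F=M+f$, $f_0=f(0)$, and
$$
\bar u:=\int_{\T^3}u\,dx,\qquad \Pi u:=\int_{\R^3}\bar u(v)\,(1,v,|v|^2)\,dv.
$$
The vector $\Pi f$ is conserved, and $\Pi f_0=0$ means that $F$ has the same
total mass, momentum and energy as $M$.

We set $\jv=(1+|v|^2)^{1/2}$, and $\|\cdot\|$ is the norm of $H^2_xL^2_v$.
Given $s\in(0,2]$ and $q>0$, let
$$
m_q(v):=e^{q\jv^s},\qquad \|u\|_{X_q}:=\|m_qu\|.
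$$
The relation $g\simeq h$ means that $g/h$ lies between two positive constants.

The global stability of $M$ is due to Guo \cite{G}. For the Coulomb potential
the linearized collision operator has no spectral gap, because fast particles
rarely collide. Strain and Guo \cite{SG} proved convergence at the rate
$\exp(-ct^{2/3})$ for smooth perturbations with Gaussian tails; see
\cite{DLSS} for rough data. Carrapatoso and Mischler extended this to slower
tails, in the following form.

\begin{theorem}\label{t-CM}{\bf(\cite[Theorem 1.1]{CM})}
Let $\nu=1$, $0<s\le2$ and $0<q<1/2$. If $\Pi f_0=0$ and $\|f_0\|_{X_q}$ is
small enough, then \eqref{e1-1} has a global solution, and
$$
\|f(t)\|\le C\exp(-ct^{s/3})\,\|f_0\|_{X_q},\qquad t\ge0.
$$
\end{theorem}

This estimate treats two processes together. The plasma becomes homogeneous in
$x$, and its average $\bar F$ becomes Maxwellian in $v$. The second process does
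not benefit from transport at the linear level, but the first one does. For a
model collision operator with constant diffusion, Su and Oberman \cite{SO}
found that a spatial oscillation is damped by a factor $\exp(-c\nu t^3)$.

For Coulomb collisions, the known bounds on the non-zero Fourier modes are
still stretched exponentials. Chaturvedi, Luk and Nguyen \cite{CLN} treated the
Vlasov--Poisson--Landau system with data of size $\eps\nu^{1/3}$ and Gaussian
tails, and obtained the rate
\begin{equation}\label{e1-3}
\min\big\{\exp(-c(\nu^{1/3}t)^{1/3}),\ \exp(-c(\nu t)^{2/3})\big\}.
\end{equation}
The recent work \cite{DHLX} on planar entropy waves gives $\exp(-ct^{2/3})$ for
the non-zero modes. Deng and Duan \cite{DD} asked whether transport can restore
exponential decay for soft potentials. They showed that it does in a bounded
domain with an inflow condition, where fast particles leave through the
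boundary; see also \cite{KS}. This mechanism is absent on the torus. As far as
we know, the following problem has remained open: \emph{does a periodic Coulomb
plasma become homogeneous exponentially fast, and at the rate $\nu^{1/3}$ when
collisions are weak?}

\medskip

We answer this question affirmatively for \eqref{e1-1} near equilibrium.

\begin{theorem}\label{t1}
Let $0<s\le2$ and $0<q\le1/4$. There are constants $\eps_0,C_1,C_2,C_3>0$,
depending only on $s$ and $q$, with the following property. If $\nu\in(0,1]$,
$\Pi f_0=0$ and $\|f_0\|_{X_q}\le\eps_0$, then \eqref{e1-1} has a global solution
$F=M+f$, unique in the sense of Lemma \ref{l3-1}, and for all $t\ge0$,
\begin{equation}\label{e1-4}
\|F(t)-\bar F(t)\|_{X_{q/2}}\le
C_1\exp\Big(-C_2\min\big\{t,\ (\nu t^3)^{s/(s+3)}\big\}\Big)\|f_0\|_{X_q}.
\end{equation}
In particular, if $s\ge3/2$, then
\begin{equation}\label{e1-5}
\|F(t)-\bar F(t)\|_{X_{q/2}}
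+\sup_{x\in\T^3}\Big|\int_{\R^3}F(t,x,v)(1,v,|v|^2)\,dv-(1,0,3)\Big|
\le C_3e^{-C_2\nu^{1/3}t}\|f_0\|_{X_q}.
\end{equation}
\end{theorem}

\begin{theorem}\label{t2}
Let $0<s\le2$ and $0<q\le1/4$. There exist constants $C_4,C_5>0$ and a smooth
datum $F_0\ge0$, independent of $\nu$ and satisfying the hypotheses of Theorem
\ref{t1}, whose solutions $F^\nu$ obey, for every $\tau>0$,
\begin{equation}\label{e1-6}
\liminf_{\nu\to0}\big\|(F^\nu-\bar F^\nu)\big((\tau/\nu)^{1/3}\big)\big\|_{L^2_{x,v}}
\ge C_4\exp\big(-C_5\tau^{s/(s+3)}\big).
\end{equation}
\end{theorem}

Smallness can be replaced by a priori bounds of the kind introduced by
Desvillettes and Villani \cite{DV}.

\begin{proposition}\label{p1}
Let $\nu=1$, and let $F\ge0$ be a global strong solution of \eqref{e1-1} with
$\Pi(F-M)=0$. Suppose that, for some $0<s\le2$, $0<\kappa<1/2$ and a sufficiently
large $\ell\ge4$,
\begin{equation}\label{e1-7}
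\sup_{t\ge0}\big(\|F(t)\|_{H^\ell_{x,v}}+\|m_\kappa F(t)\|_{L^1_{x,v}}\big)<\infty,
\qquad \inf_{t,x}\int_{\R^3}F\,dv>0.
\end{equation}
Then there are $C,c>0$ such that
$\|F(t)-\bar F(t)\|\le C\exp(-ct^{\min\{1,\,3s/(s+3)\}})$ for all $t\ge0$.
\end{proposition}

We now compare these results with earlier ones and describe the method.

\begin{itemize}
\item[(i)] For $\nu=1$, \eqref{e1-4} raises the exponent $s/3$ of Theorem
\ref{t-CM} to $\min\{1,3s/(s+3)\}$ for the non-zero modes. For Gaussian tails it
goes from $2/3$ to $1$. By \eqref{e1-5}, the density, momentum and energy fields
then reach their equilibrium values exponentially fast. The restriction
$q\le1/4$ excludes no tails, since decreasing $q$ weakens the hypothesis.

\item[(ii)] For Gaussian tails and small $\nu$, the rate in \eqref{e1-4} is
$\exp(-c(\nu^{1/3}t)^{6/5})$ up to time $\nu^{-2}$ and $e^{-ct}$ afterwards. This
should be compared with \eqref{e1-3}. Theorem \ref{t2} shows that both the time
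scale $\nu^{-1/3}$ and the power $6/5$ are optimal. The size $\eps_0$ of the
perturbation does not depend on $\nu$.

\item[(iii)] The heuristic for the rate has a counterpart in the work of Chen and Wang \cite{CW} on
Schr\"odinger operators with potential $V\simeq(1+|y|)^{-\alpha}$, $0<\alpha<2$.
There the decay $\exp(-ct^{(2-\alpha)/(2+\alpha)})$ results from balancing the
cost of reaching a radius $R$ against the weak damping at that radius. The
optimal radius is reached through a chain of increasing radii. The analogy is
close. After conjugation by $M^{1/2}$, and in the variable $y\simeq|v|^{5/2}$, the
radial part of $-Q(M,\cdot)$ behaves at infinity like such an operator with
$\alpha=2/5$. This gives the exponent $2/3$ of \cite{SG}.

For a non-zero mode, transport creates oscillations in $v$ of frequency $t$.
Collisions act on them like a potential of size at least $\nu t^2\jv^{-3}$.
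Since the speed $R$ costs $R^s$, the same balance predicts the exponent
$$
\min_{R>0}\big(R^s+\nu t^3R^{-3}\big)\simeq(\nu t^3)^{s/(s+3)}.
$$

\item[(iv)] The Feynman--Kac weight of a non-zero mode oscillates, so the
stopping times of \cite{CW} are not available. We iterate on derivatives
instead. To estimate $F(T)$ we apply $N$ times a vector field that vanishes at
time $0$ and is a multiple of $T\partial_x$ at time $T$. The $n$th application is
carried out at a radius $R_n\simeq N^{1/s}(n/N)^{1/3}$, and uses a fraction of
order $R_n^{-s}$ of the velocity weight. The grading is needed: with equal radii
the same estimates give only the power $s/(2s+3)$, which is not enough for
\eqref{e1-5}.

\item[(v)] Several other tools have known sources. Time-dependent combinations
of $\partial_v$ and $\partial_x$ are used in \cite{MX,CLX} to prove analytic
smoothing, and the field $\nabla_v+t\nabla_x$ is central in \cite{CLN}. The
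splitting in Proposition \ref{p2} follows \cite{GMM,CM}, and Lemma \ref{l2-1} is a
variant of the nonlinear estimates in \cite{G,CM}. Lemma \ref{l2-3} is a
control-theoretic form of Kawashima's argument \cite{K}; compare \cite{BZ}.
\end{itemize}

\begin{remark}
Equation \eqref{e1-1} has no self-consistent electric field, so we do not improve
\eqref{e1-3} for the full system of \cite{CLN}. Theorem \ref{t2} concerns the limit
$\nu\to0$; we prove no lower bound for fixed $\nu$ as $t\to\infty$. We make no new
claim about the decay of $\bar F-M$.
\end{remark}

Section 2 contains a linear estimate that is uniform in $\nu$. In Section 3 we
use it to prove the three results above. The Appendix states the facts quoted
from the literature.

\section{The linearized equation}
In this section we fix $s\in(0,2]$ and $q_0\in(0,1/4]$, and we let
$q\in[q_0,1/4]$. \emph{All constants depend only on $s$ and $q_0$.}

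\subsection{Preliminaries}
Let $\sigma:=A[M]$. By Lemma \ref{lA-1},
\begin{equation}\label{e2-1}
\sigma(v)\xi\cdot\xi\simeq\jv^{-3}\big(|\xi|^2+|v\wedge\xi|^2\big).
\end{equation}
Moreover $\operatorname{div}\sigma=B[M]=-\sigma v$, because $a(z)z=0$, and
$\operatorname{div}(\sigma v)=8\pi M$, because $\operatorname{div}b=-8\pi\delta_0$.
By \eqref{e1-2}, the linearized collision operator is
\begin{equation}\label{e2-2}
\LL u:=Q(M,u)+Q(u,M)=\sigma:\nabla_v^2u+\mathcal Au,\qquad
\mathcal Au:=A[u]:\nabla^2M+16\pi Mu.
\end{equation}
For a function $u$ and a vector field $J$, define
$$
\|u\|_{Y_q}^2:=\|m_q\sigma^{1/2}\nabla_vu\|^2+\|m_q\jv^{(s-3)/2}u\|^2,\qquad
\|J\|_{Z_q}:=\|m_q\sigma^{-1/2}J\|.
$$
On a given time interval $(0,T)$, $T\le\infty$, the energy norm is
$$
[u]_q:=\sup_{t}\|u(t)\|_{X_q}+\sqrt\nu\,\|u\|_{L^2_tY_q}.
$$
All these norms increase with $q$. Single bars, as in $|u|_{Y_q}$, denote the
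corresponding norms of functions of $v$ alone, and $|u|_p$ is the $L^p_v$ norm.

\begin{lemma}\label{l2-1}
With $\varrho_G:=\int G\,dv$, we have
\begin{equation}\label{e2-3}
\|J(G,f)\|_{Z_q}\le C\big(\|\jv^6G\|\,\|f\|_{Y_q}+\|\varrho_G\|_{H^2_x}\|f\|_{X_q}\big).
\end{equation}
Consequently, for all $q'\in[q_0,1/4]$, $j\ge1$ and $i\in\{1,2,3\}$,
\begin{align}
\sqrt\nu\,\|J(g,f)\|_{L^2_tZ_q}&\le C[g]_{q'}[f]_q,\label{e2-4}\\
\|J(\partial_{v_i}^jM,f)\|_{Z_q}+\|J(f,\partial_{v_i}^jM)\|_{Z_q}
&\le Cj!\,\|f\|_{Y_q}.\label{e2-5}
\end{align}
\end{lemma}
\begin{proof}
A bounded bilinear map between Hilbert spaces extends to $H^2(\T^3)$-functions
with values in these spaces, by Young's inequality for Fourier series. So for
\eqref{e2-3} it suffices to consider functions of $v$ alone, and to split $J$ into
bilinear maps bounded by one of the two terms on the right.

Since $a(v-w)v\cdot v=a(v-w)w\cdot w$ and $\jv\le\jw+|v-w|$, the Cauchy--Schwarz
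inequality gives
$$
\operatorname{tr}A[|G|]+A[|G|]v\cdot v\le C\int\frac{\jw^2|G(w)|}{|v-w|}\,dw
\le C\jv^{-1}|\jv^4G|_2.
$$
Decompose a vector into its components parallel and orthogonal to $v$, and use
\eqref{e2-1}. We find that, as quadratic forms,
\begin{equation}\label{e2-6}
\pm A[G]\le A[|G|]\le C|\jv^4G|_2\,\sigma.
\end{equation}
Hence $|A[G]\nabla f|_{Z_q}\le C|\jv^4G|_2|f|_{Y_q}$.

For the term $B[G]f$ we use $|\sigma^{-1/2}\xi|\le C\jv^{3/2}|\xi|$. Write
$b=b_0+b_1$, where $b_0\in L^{6/5}$ has compact support,
$|b_1(z)|\le C\langle z\rangle^{-2}$ and $|\nabla b_1(z)|\le C\langle z\rangle^{-3}$.
By the inequalities of H\"older, Young and Sobolev,
$$
|(b_0*G)f|_{Z_q}\le C|\jv^3(b_0*G)|_3\,|\jv^{-3/2}m_qf|_6
\le C|\jv^3G|_2\,|f|_{Y_q}.
$$
Here we used $\jv^{-3/2}|\nabla m_q|\le C\jv^{(s-3)/2}m_q$, which holds as $s\le2$.
Next, $|b_1(v-w)-b_1(v)|\le C\jv^{-3}\jw^4$. Thus
$|b_1*G-\varrho_Gb_1|\le C\jv^{-3}|\jv^6G|_2$, and
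$$
|(b_1*G-\varrho_Gb_1)f|_{Z_q}\le C|\jv^6G|_2|f|_{Y_q},\qquad
|\varrho_Gb_1f|_{Z_q}\le C|\varrho_G|\,|f|_{X_q}.
$$
This proves \eqref{e2-3}.

Both $\|\jv^6g\|$ and $\|\varrho_g\|_{H^2_x}$ are at most
$C\min\{\|g\|_{X_{q'}},\|g\|_{Y_{q'}}\}$. We get \eqref{e2-4} by taking $g$ in
$L^\infty_t$ in the first term of \eqref{e2-3} and in $L^2_t$ in the second.
Finally, Cauchy's formula on the unit circle gives
$|\partial_{v_i}^jM|+|\nabla\partial_{v_i}^jM|\le Cj!\,\jv e^{|v|}M$. Since
$\partial_{v_i}^jM$ has integral zero for $j\ge1$, \eqref{e2-5} follows.
\end{proof}

\begin{lemma}\label{l2-2}
For real functions $u$ of $v$,
$$
\int m_q^2\,u\,\sigma:\nabla^2u\,dv\le-c|u|_{Y_q}^2,\qquad
\Big|\int m_q^2\,u\,\nabla\cdot J\,dv\Big|\le C|J|_{Z_q}|u|_{Y_q}.
$$
\end{lemma}
\begin{proof}
We have $\nabla m_q=\vartheta vm_q$ with $\vartheta=qs\jv^{s-2}\in(0,1/2]$. Put
$z=m_qu$. Since $\sigma:\nabla^2u=\nabla\cdot(\sigma\nabla u)+\sigma v\cdot\nabla u$,
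integration by parts yields
\begin{align*}
\int m_q^2\,u\,\sigma:\nabla^2u\,dv
&=-\int\sigma(\nabla z-\vartheta vz)\cdot\big(\nabla z+(\vartheta-1)vz\big)\,dv\\
&=-\int\sigma\nabla z\cdot\nabla z\,dv
-\int\big(\vartheta(1-\vartheta)\,\sigma v\cdot v+4\pi M\big)z^2\,dv.
\end{align*}
By \eqref{e2-1}, the last bracket is comparable to $\jv^{s-3}$, and
$\vartheta^2\sigma v\cdot v\le C\jv^{s-3}$. This gives the first inequality. The
second follows from the same bound after an integration by parts.
\end{proof}

For $\mu\ge0$ we consider the equation
\begin{equation}\label{e2-7}
\partial_tu+\mu u+v\cdot\nabla_xu-\nu\LL u=\nu\nabla_v\cdot J+S,
\end{equation}
with $u(0)\in X_q$, $J\in L^2_tZ_q$ and $S\in L^2_tX_q$. Each Fourier mode solves a
linear parabolic equation in $v$ with smooth coefficients, and $\mathcal A$ is
bounded on $X_q$. Hence Lemma \ref{l2-2} and the usual truncation in $v$ give, on
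bounded intervals, a unique solution with $[u]_q<\infty$, for which the energy
estimates below are justified. The same holds with $\sigma:\nabla_v^2$ in place of
$\LL$.

Regularity also propagates. An $x$-derivative commutes with \eqref{e2-7}. A
$v$-derivative produces an $x$-derivative and terms covered by \eqref{e2-3}. Thus,
if $u(0)\in C_c^\infty$, $S=0$, and all $(x,v)$-derivatives of $J$ lie in
$L^2_tZ_q$, then all $(x,v)$-derivatives of $u$ have finite energy norm on bounded
intervals.

\subsection{An estimate uniform in the collision frequency}
Let $\HH=L^2(M^{-1}dv)$, with complex scalars. Let $P$ be the orthogonal
projection onto $\NN=\operatorname{span}\{M,v_1M,v_2M,v_3M,|v|^2M\}$, and put
$$
|h|_*^2:=\int\big(|\sigma^{1/2}\nabla h|^2+\jv^{-1}|h|^2\big)M^{-1}\,dv.
$$
Since $q\le1/4$, we have $|h|_{X_q}\le C|h|_\HH$ and $|h|_{Y_q}\le C|h|_*$. By
\eqref{e2-2} and \eqref{e2-6},
\begin{equation}\label{e2-8}
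|\jv^{1/2}\mathcal Ag|_\HH\le C|g|_{Y_q}.
\end{equation}

\begin{lemma}\label{l2-3}
Let $\omega\in\mathbb S^2$, and let $\phi\in\NN$ with $|\phi|_\HH=1$. There is a
smooth curve $\Phi(r)$, $0\le r\le1$, with values in $M$ times the polynomials of
degree at most three, such that
$$
\Phi(0)=\phi,\qquad\Phi(1)=0,\qquad P\big(\Phi'-i(v\cdot\omega)\Phi\big)=0.
$$
The coefficients of $\Phi$ and $\Phi'$ are bounded by an absolute constant.
\end{lemma}
\begin{proof}
Let $V$ be multiplication by $v\cdot\omega$, and let $\NN_1=(I-P)V\NN$. Consider the
system $y'=iPVy+iPV\zeta$, with state $y\in\NN$ and control $\zeta\in\NN_1$.

Suppose that $y$ is an eigenvector of the self-adjoint map $PV|_\NN$ and is
orthogonal to $PV\NN_1$. Then $(I-P)Vy=0$, so $y$ is an eigenfunction of $V$, which
is impossible. By Lemma \ref{lA-2}, some $\zeta\in C_c^\infty((0,1);\NN_1)$ steers
$y(0)=\phi$ to $y(1)=0$. Take $\Phi=y+\zeta$. The bounds are uniform, because we can
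choose $\Phi$ linear in $\phi$ and reduce to a single $\omega$ by rotation.
\end{proof}

\begin{proposition}\label{p2}
Let $0<\nu\le1$, $\mu\ge0$ and $0<T\le\infty$. If $u$ solves \eqref{e2-7} on $(0,T)$
and $\Pi u(t)=0$ for all $t$, then
\begin{equation}\label{e2-9}
[u]_q\le C\Big(\|u(0)\|_{X_q}+\sqrt\nu\,\|J\|_{L^2_tZ_q}
+\mu^{-1/2}\|S\|_{L^2_tX_q}\Big).
\end{equation}
The last term is omitted when $S=0$.
\end{proposition}
\begin{proof}
We may assume $T<\infty$. Denote the bracket in \eqref{e2-9} by $E$. Write $u=g+h$,
where $g(0)=u(0)$, $h(0)=0$ and
\begin{align*}
\partial_tg+\mu g+v\cdot\nabla_xg-\nu\sigma:\nabla_v^2g&=\nu\nabla_v\cdot J+S,\\
\partial_th+\mu h+v\cdot\nabla_xh-\nu\LL h&=\nu\mathcal Ag.
\end{align*}
Lemma \ref{l2-2} gives
$$
\frac12\frac d{dt}\|g\|_{X_q}^2+\mu\|g\|_{X_q}^2+c\nu\|g\|_{Y_q}^2
\le C\nu\|J\|_{Z_q}\|g\|_{Y_q}+\|S\|_{X_q}\|g\|_{X_q},
$$
and therefore $[g]_q\le CE$.

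By \eqref{e2-8}, we can solve for $h$ with the stronger weight $M^{-1/2}$. Let $g_k$
and $h_k$, $k\in\mathbb Z^3$, be the Fourier coefficients in $x$. From Lemma
\ref{lA-1} and \eqref{e2-8},
\begin{equation}\label{e2-10}
\sup_t|h_k|_\HH^2+\nu\int_0^T|(I-P)h_k|_*^2\,dt
\le C\nu\int_0^T|g_k|_{Y_q}|h_k|_*\,dt.
\end{equation}
We claim that
\begin{equation}\label{e2-11}
\int_0^T|Ph_k|_\HH^2\,dt\le C\int_0^T\big(|(I-P)h_k|_*^2+|g_k|_{Y_q}^2\big)\,dt.
\end{equation}

{\bf Case 1: $k=0$.} We have $\Pi h=-\Pi g$. Hence $|Ph_0|_\HH\le C|g_0|_{Y_q}$.

{\bf Case 2: $k\ne0$.} Extend $g$ and $h$ by zero to negative times. The equation
for $h$ remains true, since $h(0)=0$. Fix $t$, put $\omega=k/|k|$, and set
$$
\tilde h(r):=e^{-\mu r/|k|}h_k(t-r/|k|),\qquad
\tilde g(r):=e^{-\mu r/|k|}g_k(t-r/|k|).
$$
Then $\tilde h'=i(v\cdot\omega)\tilde h-\nu|k|^{-1}(\LL\tilde h+\mathcal A\tilde g)$.
With $\Phi$ from Lemma \ref{l2-3},
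$$
\frac d{dr}\langle\tilde h,\Phi\rangle_\HH
=\big\langle(I-P)\tilde h,\ \Phi'-i(v\cdot\omega)\Phi-\nu|k|^{-1}\LL\Phi\big\rangle_\HH
-\nu|k|^{-1}\langle\mathcal A\tilde g,\Phi\rangle_\HH.
$$
The function paired with $(I-P)\tilde h$ is bounded by $M$ times a fixed
polynomial, because $\nu/|k|\le1$. Integrating over $(0,1)$ and taking the
supremum over $\phi$, we obtain
$$
|Ph_k(t)|_\HH\le C\int_0^1\big(|(I-P)h_k|_*+|g_k|_{Y_q}\big)(t-r/|k|)\,dr.
$$
Minkowski's inequality gives \eqref{e2-11}.

All norms on $\NN$ are equivalent. So \eqref{e2-10}, \eqref{e2-11} and Young's
inequality imply
$$
\sup_t|h_k|_\HH^2+\nu\int_0^T|h_k|_*^2\,dt\le C\nu\int_0^T|g_k|_{Y_q}^2\,dt.
$$
Multiply by $(1+|k|^2)^2$ and sum over $k$. This yields $[h]_q\le C[g]_q\le CE$.
\end{proof}

\section{The nonlinear equation}
Now $s$ and $q$ are as in Theorem \ref{t1}, and we apply Section 2 with $q_0=q/2$.
Put $D:=\partial_t+v\cdot\nabla_x$. Equation \eqref{e1-1} becomes
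$Df-\nu\LL f=\nu Q(f,f)$.

\subsection{Proof of Theorem \ref{t1}: existence}
Given $f_0$ with $\Pi f_0=0$, define $f^{(0)}=0$ and
\begin{equation}\label{e3-1}
Df^{(l+1)}-\nu\LL f^{(l+1)}=\nu Q(f^{(l)},f^{(l)}),\qquad f^{(l+1)}(0)=f_0.
\end{equation}
Since $\Pi Q(g,g)=\Pi\LL g=0$ for every $g$, all iterates satisfy $\Pi f^{(l)}=0$.

\begin{lemma}\label{l3-1}
There are $\eps_0,\eps_1>0$, independent of $\nu$, with the following property. If
$\|f_0\|_{X_q}\le\eps_0$, then $f^{(l)}$ converges in the norm $[\cdot]_q$ on
$(0,\infty)$ to a solution $f$, which depends continuously on $f_0$ and satisfies
$[f]_q\le C\|f_0\|_{X_q}\le\eps_1$. It is the only solution with datum $f_0$ whose
energy norm is finite on bounded intervals and whose $X_q$ norm stays below
$\eps_1$.
\end{lemma}
\begin{proof}
By \eqref{e2-9} with $\mu=0$ and by \eqref{e2-4}, the iteration is a contraction on
a small ball of the energy space. This gives all claims except the last.

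Let $\tilde f$ be another such solution, and put $d=f-\tilde f$. Then $\Pi d=0$ and
$Dd-\nu\LL d=\nu Q(d,f)+\nu Q(\tilde f,d)$. On an interval $I$ at whose left end $d$
vanishes, \eqref{e2-3} and \eqref{e2-9} give
$$
[d]_q\le C\big(\eps_1+\sqrt\nu\,\|\tilde f\|_{L^2(I;Y_q)}\big)[d]_q.
$$
If $\eps_1$ is small and $I$ is short, then $d=0$ on $I$. Hence $d\equiv0$.
\end{proof}

\subsection{Proof of Theorem \ref{t1}: decay}
The main step is the following bound on high derivatives in $x$.

\begin{proposition}\label{p3}
If $\eps_0$ is small enough, then for all $T>0$, all integers $N\ge1$ and
$i\in\{1,2,3\}$,
\begin{equation}\label{e3-2}
\|\partial_{x_i}^Nf(T)\|_{X_{q/2}}\le C\|f_0\|_{X_q}
\bigg[C\Big(\frac NT+\frac{N^{(s+3)/(2s)}}{(\nu T^3)^{1/2}}\Big)\bigg]^N.
\end{equation}
\end{proposition}
\begin{proof}
By Lemma \ref{l3-1} and weak lower semicontinuity, it suffices to prove
\eqref{e3-2} for the iterates \eqref{e3-1} when $f_0\in C_c^\infty$ and $\Pi f_0=0$.
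By the remarks after \eqref{e2-7}, Leibniz's rule and induction, all
$(x,v)$-derivatives of all iterates then have finite energy norm on $(0,T)$. In
this proof $f$ stands for $f^{(l+1)}$ and $\tilde f$ for $f^{(l)}$.

{\bf Step 1: the vector field.} For $0\le t\le T$, put
$$
\alpha(t):=\frac tT\Big(1-\frac tT\Big),\qquad
\beta(t):=\int_0^t\alpha(r)\,dr,\qquad
H:=\alpha(t)\partial_{v_i}+\beta(t)\partial_{x_i}.
$$
Then $0\le\alpha\le1$, $|\alpha'|\le1/T$, and
\begin{equation}\label{e3-3}
H|_{t=0}=0,\qquad H|_{t=T}=\frac T6\,\partial_{x_i}.
\end{equation}
Since $\beta'=\alpha$, we have $DH-HD=\alpha'\partial_{v_i}$. This operator commutes
with $H$, so $DH^n-H^nD=n\alpha'\partial_{v_i}H^{n-1}$. Also, $Q$ is local in $x$
and commutes with translations in $v$. Hence $HQ(G,g)=Q(HG,g)+Q(G,Hg)$.

Define
$$
u_n:=e^{-nt/T}H^nf,\qquad\tilde u_n:=e^{-nt/T}H^n\tilde f,\qquad
M_n:=e^{-nt/T}\alpha^n\partial_{v_i}^nM.
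$$
Applying $e^{-nt/T}H^n$ to \eqref{e3-1}, we get
\begin{equation}\label{e3-4}
Du_n+\frac nTu_n-\nu\LL u_n=\nu\nabla_v\cdot J_n+S_n,
\end{equation}
where $S_n=n\alpha'e^{-t/T}\partial_{v_i}u_{n-1}$, $S_0=0$, and
$$
J_n=\sum_{j=1}^n\binom nj\big(J(M_j,u_{n-j})+J(u_{n-j},M_j)\big)
+\sum_{j=0}^n\binom njJ(\tilde u_j,\tilde u_{n-j}).
$$
By \eqref{e3-3}, $u_n(0)=0$ for $n\ge1$.

The spatial average of $H^nf$ is $\alpha^n\partial_{v_i}^n\bar f$, and the span of
$1,v,|v|^2$ is stable under differentiation. Therefore $\Pi u_n=0$, and
Proposition \ref{p2} applies to \eqref{e3-4} with $\mu=n/T$.

{\bf Step 2: the chain of radii.} For $0\le n\le N$, set
$$
q_n:=q\Big(1-\frac12\Big(\frac nN\Big)^{1-s/3}\Big),
$$
so that $q_n$ decreases from $q$ to $q/2$. For $n\ge1$, concavity gives
$q_{n-1}-q_n\ge\frac q6N^{-1}(n/N)^{-s/3}$. Thus
$$
R_n:=(q_{n-1}-q_n)^{-1/s}\le CN^{1/s}(n/N)^{1/3},\qquad
\jv^{3/2}m_{q_n}\le CR_n^{3/2}m_{q_{n-1}}.
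$$
By \eqref{e2-1}, $|\xi|\le C\jv^{3/2}|\sigma^{1/2}\xi|$. Hence
$\|S_n\|_{X_{q_n}}\le C(n/T)R_n^{3/2}\|u_{n-1}\|_{Y_{q_{n-1}}}$, and
\begin{equation}\label{e3-5}
\Big(\frac nT\Big)^{-1/2}\|S_n\|_{L^2_tX_{q_n}}
\le C\Big(\frac{nR_n^3}{\nu T}\Big)^{1/2}[u_{n-1}]_{q_{n-1}}
\le Cn\Lambda\,[u_{n-1}]_{q_{n-1}},
\end{equation}
where
$$
\Lambda:=N^{(3-s)/(2s)}(\nu T)^{-1/2}.
$$
The radii have been chosen so that $\Lambda$ does not depend on $n$.

{\bf Step 3: summation.} Put $e_n=[u_n]_{q_n}/n!$,
$\tilde e_n=[\tilde u_n]_{q_n}/n!$ and $e_{-1}=0$. We have $q_n\le q_{n-j}$ and
$e^{-jt/T}\alpha^j\le1$. So \eqref{e2-4} and \eqref{e2-5} give
$$
\frac{\sqrt\nu}{n!}\,\|J_n\|_{L^2_tZ_{q_n}}
\le C\sum_{j=1}^ne_{n-j}+C\sum_{j=0}^n\tilde e_j\tilde e_{n-j}.
$$
We insert this and \eqref{e3-5} into \eqref{e2-9}. There is a constant $K\ge1$,
depending only on $s$ and $q$, such that for $0\le n\le N$,
$$
e_n\le K\Big(\mathbf 1_{\{n=0\}}\|f_0\|_{X_q}+\Lambda e_{n-1}
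+\sum_{j=1}^ne_{n-j}+\sum_{j=0}^n\tilde e_j\tilde e_{n-j}\Big).
$$
Let $\rho:=(2K(2+\Lambda))^{-1}\le1/2$, $\Sigma:=\sum_{n=0}^N\rho^ne_n$ and
$\tilde\Sigma:=\sum_{n=0}^N\rho^n\tilde e_n$. These sums are finite, and
$$
\Sigma\le K\|f_0\|_{X_q}+K(\Lambda+2)\rho\,\Sigma+K\tilde\Sigma^2.
$$
Hence $\Sigma\le2K(\|f_0\|_{X_q}+\tilde\Sigma^2)$. Assume $16K^2\eps_0\le1$. Then
$\tilde\Sigma\le4K\|f_0\|_{X_q}$ implies $\Sigma\le4K\|f_0\|_{X_q}$. Since
$f^{(0)}=0$, this bound holds for every iterate.

Finally, \eqref{e3-3} shows that $u_N(T)=(T/(6e))^N\partial_{x_i}^Nf(T)$. Therefore
$$
\|\partial_{x_i}^Nf(T)\|_{X_{q/2}}
\le4K\|f_0\|_{X_q}\,N!\Big(\frac{6e}{\rho T}\Big)^N
\le4K\|f_0\|_{X_q}\Big(\frac{12eKN(2+\Lambda)}T\Big)^N,
$$
which is \eqref{e3-2}.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{t1}$]
Fix $T>0$ and let $N=\lfloor\eta\min\{T,(\nu T^3)^{s/(s+3)}\}\rfloor$, with
$\eta\in(0,1)$. As $(s+3)/(2s)\ge1$, the square bracket in \eqref{e3-2} is at most
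$2C\eta$. We fix $\eta$ so that this is at most $e^{-1}$.

Every $k\in\mathbb Z^3\setminus\{0\}$ has a coordinate with $|k_i|\ge1$. So, if
$N\ge1$,
$$
\|F(T)-\bar F(T)\|_{X_{q/2}}\le\sum_{i=1}^3\|\partial_{x_i}^Nf(T)\|_{X_{q/2}}
\le Ce^{-N}\|f_0\|_{X_q}.
$$
If $N=0$, the resulting bound follows from Lemma \ref{l3-1}. This proves
\eqref{e1-4}.

For $s\ge3/2$ we have $\min\{t,(\nu t^3)^{s/(s+3)}\}\ge\nu^{1/3}t-1$. Since
$\Pi f=0$, the vector inside the supremum in \eqref{e1-5} equals
$\int(F-\bar F)(1,v,|v|^2)\,dv$. Now \eqref{e1-5} follows from \eqref{e1-4} and the
embedding $H^2(\T^3)\subset L^\infty(\T^3)$.
\end{proof}

\subsection{Proof of Theorem \ref{t2}: the lower bound}
\begin{proof}[Proof of Theorem $\ref{t2}$]
Let $\psi:=\exp(-\frac32q\jv^s)$, and let $\psi_M$ be the element of $\NN$ with
$\Pi\psi_M=\Pi\psi$. For small $\eps>0$, take
$$
f_0:=\psi_0+\eps\psi\cos x_1,\qquad\psi_0:=2\eps(\psi-\psi_M).
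$$
Then $\Pi f_0=0$ and $\|f_0\|_{X_q}\le C\eps$. We have $\psi_M=o(\psi)$ at infinity,
so $F_0\ge M-2\eps|\psi_M|+\eps\psi\ge0$ when $\eps$ is small. By \eqref{e2-6}, we
may also assume that $\gamma:=A[M+\psi_0]_{11}$ satisfies
$0\le\gamma\le2\sigma_{11}$.

Fix $\tau>0$, put $T=(\tau/\nu)^{1/3}$, and let $\nu$ be so small that $\nu T\le1$.
On $[0,T]$ define
$$
g:=\eps\cos(x_1-tv_1)\,e^{-\nu t^3\gamma(v)/3}\psi(v),\qquad
f^*:=\psi_0+g,\qquad F^*:=M+f^*.
$$
We show that $f^*$ is an approximate solution. Constants marked with $\tau$ may
depend on $\tau$, but not on $\nu$.

Clearly $DF^*=-\nu t^2\gamma g$. The derivatives of $\gamma$ are bounded and
$\nu t^3\le\tau$, so
$$
|\nabla_v^2F^*+t^2g\,\mathrm e_1\otimes\mathrm e_1|\le C_\tau(1+t)\jv^2\psi,
$$
where $\mathrm e_1=(1,0,0)$. Since $|\nabla a(z)|\le C|z|^{-2}$ is locally
integrable, one integration by parts in the convolution gives
$|A[g]|\le C_\tau(1+t)^{-1}$. By \eqref{e1-2}, the error $S:=DF^*-\nu Q(F^*,F^*)$
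therefore satisfies $|S|\le C_\tau\nu(1+t)\jv^2\psi$. It is a trigonometric
polynomial of degree at most two in $x_1$. Hence
$$
\|S(t)\|_{X_q}\le C_\tau\nu(1+t).
$$

The function $d:=e^{-t/T}(f-f^*)$ satisfies $d(0)=0$, $\Pi d=0$ and
$$
Dd+\frac1Td-\nu\LL d=\nu\nabla_v\cdot\big(J(d,f)+J(f^*,d)\big)-e^{-t/T}S.
$$
We have $[f]_q+\sup_t\|f^*\|_{X_q}\le C\eps$, with $C$ independent of $\tau$. By
\eqref{e2-3}, \eqref{e2-4} and Proposition \ref{p2},
$$
[d]_q\le C\eps\big(1+\sqrt{\nu T}\,\big)[d]_q+C_\tau\nu T(1+T).
$$
Fix $\eps$, independently of $\tau$, so small that the first term can be absorbed.
Then
$$
\|f(T)-f^*(T)\|_{X_q}\le C_\tau\nu^{1/3}.
$$
Since $\bar g=0$, it follows that
$$
\lim_{\nu\to0}\|F^\nu(T)-\bar F^\nu(T)\|_{L^2_{x,v}}^2
=\frac{\eps^2}2\int_{\R^3}e^{-2\tau\gamma(v)/3}\psi(v)^2\,dv.
$$

For $R\ge1$, \eqref{e2-1} gives $\gamma\le CR^{-3}$ on the unit ball centred at
$R\mathrm e_1$. So the last integral is at least $c\exp(-C(R^s+\tau R^{-3}))$. The
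choice $R=1+\tau^{1/(s+3)}$ proves \eqref{e1-6}.
\end{proof}

\subsection{Proof of Proposition \ref{p1}: large solutions}
\begin{proof}[Proof of Proposition $\ref{p1}$]
Since $\ell\ge4$, the function $F$ is bounded. Hence $m_{\kappa/2}F$ is bounded in
$L^2_{x,v}$, uniformly in time. On each set $\T^3\times K$, with $K$ a unit cube,
interpolate between this bound and the $H^4$ bound. For some small $q\in(0,1/4]$,
we find that $f=F-M$ is bounded in $X_{2q}$ and in $Y_q$, uniformly in time.

By Lemma \ref{lA-3}, $\|f(t)\|\to0$. Therefore
$\|f(t)\|_{X_q}\le\|f(t)\|^{1/2}\|f(t)\|_{X_{2q}}^{1/2}\to0$. Choose $t_0$ such that
$\|f(t)\|_{X_q}\le\min\{\eps_0,\eps_1\}$ for all $t\ge t_0$. By Lemma \ref{l3-1},
$f(t_0+\cdot)$ is the solution of Theorem \ref{t1} with datum $f(t_0)$. The claim
follows from \eqref{e1-4}.
\end{proof}

\section{Appendix}
The proofs above use three published results. The first is the weak coercivity
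of the linearized collision operator, in the notation of Section 2.

\begin{lemma}\label{lA-1}{\rm(\cite{DL,G}; see also \cite[Section 2]{CM})}
The matrix $\sigma$ is smooth with bounded derivatives. It has an eigenvalue
comparable to $\jv^{-3}$ in the direction of $v$, and a double eigenvalue
comparable to $\jv^{-1}$ on $v^\perp$. The operator $\LL$ is symmetric in $\HH$, its
kernel is $\NN$, and there is $c>0$ such that
$$
-\langle\LL h,h\rangle_\HH\ge c\,|(I-P)h|_*^2.
$$
\end{lemma}

The second is the Hautus criterion for controllability.

\begin{lemma}\label{lA-2}{\rm(\cite{H})}
Let $\mathsf A:E\to E$ and $\mathsf B:E_1\to E$ be linear maps between
finite-dimensional complex Hilbert spaces. Suppose that no eigenvector of
$\mathsf A^*$ is orthogonal to the range of $\mathsf B$. Then the system
$y'=\mathsf Ay+\mathsf B\zeta$ can be steered from any state to any other in time
one.
\end{lemma}

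The control may be taken in $C_c^\infty((0,1);E_1)$. Indeed, the states reached from
$0$ by such controls form a dense subspace of $E$, hence all of $E$.

The third, which builds on \cite{DV}, is needed only for Proposition \ref{p1}.

\begin{lemma}\label{lA-3}{\rm(\cite[Corollary 1.4]{CM})}
There is $\ell$ such that, under the assumptions of Proposition \ref{p1},
$\|F(t)-M\|\le C\exp(-ct^{s/3})$ for some $C,c>0$ and all $t\ge0$.
\end{lemma}

\begin{thebibliography}{99}
\bibitem{BZ} Beauchard, K. and Zuazua, E.: Large time asymptotics for partially
dissipative hyperbolic systems, \emph{Arch. Ration. Mech. Anal.}, {\bf199} (2011),
177--227.

\bibitem{CLX} Cao, H., Li, W.-X. and Xu, C.-J.: Analytic smoothing effect of the
spatially inhomogeneous Landau equations for hard potentials,
\emph{J. Math. Pures Appl.}, {\bf176} (2023), 138--182.

\bibitem{CM} Carrapatoso, K. and Mischler, S.: Landau equation for very soft and
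Coulomb potentials near Maxwellians, \emph{Ann. PDE}, {\bf3} (2017), paper no.~1.
Numbering as in arXiv:1512.01638.

\bibitem{CLN} Chaturvedi, S., Luk, J. and Nguyen, T.T.: The Vlasov--Poisson--Landau
system in the weakly collisional regime, \emph{J. Amer. Math. Soc.}, {\bf36} (2023),
1103--1189.

\bibitem{CW} Chen, X. and Wang, J.: Sharp two-sided heat kernel estimates for
Schr\"odinger operators with decaying potentials, arXiv:2401.09005.

\bibitem{DL} Degond, P. and Lemou, M.: Dispersion relations for the linearized
Fokker--Planck equation, \emph{Arch. Ration. Mech. Anal.}, {\bf138} (1997), 137--167.

\bibitem{DD} Deng, D. and Duan, R.: Spectral gap formation to kinetic equations with
soft potentials in bounded domain, \emph{Comm. Math. Phys.}, {\bf397} (2023),
1441--1489.

\bibitem{DV} Desvillettes, L. and Villani, C.: On the trend to global equilibrium for
spatially inhomogeneous kinetic systems: the Boltzmann equation,
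\emph{Invent. Math.}, {\bf159} (2005), 245--316.

\bibitem{DHLX} Duan, R., Huang, F., Li, R. and Xu, L.: Nonlinear stability and optimal
decay rate of the planar entropy wave for Landau equation, arXiv:2606.14158.

\bibitem{DLSS} Duan, R., Liu, S., Sakamoto, S. and Strain, R.M.: Global mild solutions
of the Landau and non-cutoff Boltzmann equations, \emph{Comm. Pure Appl. Math.},
{\bf74} (2021), 932--1020.

\bibitem{GMM} Gualdani, M.P., Mischler, S. and Mouhot, C.: Factorization of
non-symmetric operators and exponential $H$-theorem,
\emph{M\'em. Soc. Math. Fr.}, {\bf153} (2017).

\bibitem{G} Guo, Y.: The Landau equation in a periodic box, \emph{Comm. Math. Phys.},
{\bf231} (2002), 391--434.

\bibitem{H} Hautus, M.L.J.: Controllability and observability conditions of linear
autonomous systems, \emph{Indag. Math.}, {\bf31} (1969), 443--448.

\bibitem{K} Kawashima, S.: The Boltzmann equation and thirteen moments,
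\emph{Japan J. Appl. Math.}, {\bf7} (1990), 301--320.

\bibitem{KS} Kim, C. and Seo, J.: Boundary-driven nonequilibrium for the Coulomb Landau
equation, arXiv:2610.30111.

\bibitem{MX} Morimoto, Y. and Xu, C.-J.: Analytic smoothing effect for the nonlinear
Landau equation of Maxwellian molecules, \emph{Kinet. Relat. Models}, {\bf13} (2020),
951--978.

\bibitem{SG} Strain, R.M. and Guo, Y.: Exponential decay for soft potentials near
Maxwellian, \emph{Arch. Ration. Mech. Anal.}, {\bf187} (2008), 287--339.

\bibitem{SO} Su, C.H. and Oberman, C.: Collisional damping of a plasma echo,
\emph{Phys. Rev. Lett.}, {\bf20} (1968), 427--429.
\end{thebibliography}
\end{document}
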